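\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[margin=28mm]{geometry}
\usepackage[hidelinks]{hyperref}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Lap}{Lap}
\DeclareMathOperator{\Jan}{Jan}
\DeclareMathOperator{\symb}{symb}
\newcommand{\CC}{\mathbb C}
\newcommand{\bK}{\mathbb K}
\newcommand{\bO}{\mathbb O}
\newcommand{\OO}{\mathcal O}
\newcommand{\mcC}{\mathcal C}
\newcommand{\mcD}{\mathcal D}
\newcommand{\mcH}{\mathcal H}
\newcommand{\mcJ}{\mathcal J}
\newcommand{\mcL}{\mathcal L}
\newcommand{\mcP}{\mathcal P}
\newcommand{\mcS}{\mathcal S}
\newcommand{\mcW}{\mathcal W}
\newcommand{\mcZ}{\mathcal Z}
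\newcommand{\gra}{\mathfrak a}
\newcommand{\grs}{\mathfrak s}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\hc}{\widehat{\mathbf c}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Invariant distributions and their numerators]
{Invariant distributions and their numerators\\
in the rational Bernstein center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
On each Bernstein component, the invariant distributions with bounded
support modulo conjugation form a module over the Bernstein center. We
determine this module for every connected reductive group over every
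non-Archimedean local field. It is a module of vector-valued rational
functions with logarithmic poles, cut out by inequalities which involve
only Harish-Chandra's $\mu$-function. We also give explicit generators.

For $\GL(N)$, Braverman and Kazhdan showed that the least common
denominator of these distributions is a discriminant. We show that their
numerators are exactly the symmetric Laurent polynomials satisfying wheel
conditions. Their conjecture on the existence of a common denominator
for all groups is a consequence of our description.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Basic notation}
We work over a non-Archimedean local field $F$ of arbitrary
characteristic, whose residue field has $q$ elements. The group $G$ is
connected and reductive over $F$, and one letter denotes both an
algebraic group and its group of $F$-points. Fix a minimal parabolic
subgroup with Levi factor $M_0$. All Levi and parabolic subgroups are
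assumed to contain $M_0$. For a Levi subgroup $M$, let $W^M$ be its
relative Weyl group, $X(M)$ its torus of unramified characters, and
$\Omega(M)$ its variety of cuspidal supports. Put $W=W^G$.

The Bernstein center is $\mcZ_G=\OO(\Omega(G))=\prod_\grs Z_\grs$, and
$e_\grs$ is the unit of $Z_\grs$. Each component $\grs$ has the form
$T_\grs/W_\grs$, where $T_\grs$ is the $X(M_\grs)$-orbit of a
supercuspidal representation of a Levi subgroup $M_\grs$ and $W_\grs$
is a finite group.

\subsection{Bounded distributions and the rational Bernstein center}
Put $\mcH_G=C_c^\infty(G)$. Let $\mcD_G^c$ be the space of invariant
distributions supported in the conjugates of some compact set; we call
them \emph{bounded}. The center acts on distributions by
$(z\alpha)(h)=\alpha(z*h)$, and we put $\delta(h)=h(1)$. Inversion
preserves $\mcD_G^c$, turns this action into convolution, and turns
$z\delta$ into the essentially compact distribution $z$. Our convention
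is therefore equivalent to that of \cite{BK}.

Braverman and Kazhdan conjectured that the ideal of common denominators
$$
 \mcJ_G=\{z\in\mcZ_G: z\mcD_G^c\subset\mcZ_G\delta\}
$$
contains a non-zero-divisor \cite[Conjecture 1.1]{BK}. Their main
theorem \cite[Theorem 1.4]{BK} says that for a product of general linear
groups $\mcJ_G$ is generated by a discriminant. They also compute
$\mcJ_G$ for $\mathrm{SL}(2)$, where some bounded distributions are
torsion.

The ideal $\mcJ_G$ does not say which fractions come from bounded
distributions, nor what the torsion is. We answer both questions for all
$G$, by determining the $Z_\grs$-modules
$$
 \mcD^c_\grs=e_\grs\mcD_G^c .
$$
We work one component at a time because the infinite product $\mcZ_G$
need not preserve $\mcD_G^c$.

\subsection{Cuspidal virtual characters and the $\mu$-function}
Let $R(M)=\bigoplus_{y\in\Omega(M)}R_y(M)$ be the complexified
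Grothendieck group of representations of finite length, graded by
cuspidal support. Let $C_y(M)\subset R_y(M)$ be the subspace killed by
all proper Jacquet functors. It is a line if $y$ is a supercuspidal
representation of $M$. In general it vanishes unless $y$ is unitary up
to a character of $M$, and in that case it is isomorphic to the space of
elliptic virtual representations with support $y$
(Section~\ref{SS:cuspidal}). The latter is computed by the Knapp--Stein
$R$-group \cite[Section 2]{A2}.

Fix $\grs$. Let $Y_M$ be the set of $y\in\Omega(M)$ lying over $\grs$
with $C_y(M)\ne0$. It is a finite union of $X(M)$-orbits, each of which
we view as the quotient of $X(M)$ by a finite subgroup. Twisting makes
the spaces $C_y(M)$ into an equivariant vector bundle $\mcC_M$ on $Y_M$.
Over $T_\grs\subset Y_{M_\grs}$ it is the trivial line bundle.

For $M\subset L$ let $\mu_M^L$ be Harish-Chandra's $\mu$-function for
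induction from $M$ to $L$; see Section~\ref{SS:mu}. It is a nonzero
rational function on every $X(M)$-orbit in $\Omega(M)$.

\subsection{The module of bounded distributions}
For an irreducible subvariety $S$ of a smooth variety and a regular
function $f$, let $\ord_Sf$ be the multiplicity of $f$ at a general
point of $S$. Put $\ord_S(f/g)=\ord_Sf-\ord_Sg$. For a rational section
of a vector bundle, take the least order of its coordinates.

\begin{definition}\label{D:log}
Let $\mcL_M$ be the module of rational sections $\phi$ of $\mcC_M$ such
that, for every irreducible closed subvariety $S\subset Y_M$ of positive
codimension,
\begin{equation}\label{E:log}
 \ord_S\phi\geq-\codim S,\qquad
 \text{with equality only if }\ord_S\mu_M^G<0 .
\end{equation}
Put $\mcL_\grs=\bigl(\bigoplus_M\mcL_M\bigr)^W$. Write $\mcL(T_\grs)$
for the rational functions on $T_\grs$ satisfying \eqref{E:log}, and
$\mu_\grs$ for the function $\mu^G_{M_\grs}$ on $T_\grs$.
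\end{definition}

\begin{theorem}\label{T:main}
For every $G$ and $\grs$, the space $\mcD_\grs^c$ is contained in
$\mcD_G^c$ and is stable under $Z_\grs$. There is an isomorphism of
$Z_\grs$-modules
$$
 \symb:\mcD_\grs^c\xrightarrow{\ \sim\ }\mcL_\grs .
$$
It sends $e_\grs\delta$ to the section which is a nonzero constant
multiple of $\mu_\grs$ on $T_\grs$ and is zero outside the conjugates of
$T_\grs$.
\end{theorem}

The module also has explicit generators. A \emph{flag} $\bQ$ from $M$ to
$L$ is a chain of Levi subgroups $M=L_0\subset\dots\subset L_k=L$,
$k\geq0$, together with maximal parabolic subgroups $Q_i\subset L_i$
with Levi factors $L_{i-1}$. Let $\partial_i$ be the invariant vector
field on $Y_M$ in the direction of the modulus character of $Q_i$, and
put
$$
 \omega_\bQ=\prod_{i=1}^k\partial_i\log\mu_M^{L_i}.
$$

\begin{theorem}\label{T:generators}
The module $\mcL_\grs$ is the linear span of the sums
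$\sum_{w\in W}w(b\,\omega_\bQ)$, where $\bQ$ is a flag starting at some
$M$ and $b$ is a regular section of $\mcC_M$.
\end{theorem}

\begin{corollary}\label{C:fractions}
The $Z_\grs$-module $\mcD_\grs^c$ is finitely generated. It is the direct
sum of $\mcL(T_\grs)^{W_\grs}$ and of its torsion submodule, which is the
part of $\mcL_\grs$ indexed by the $M$ not conjugate to $M_\grs$.
Moreover:
\begin{enumerate}
\item For $a,b\in Z_\grs$ with $b\ne0$, the equation $b\alpha=a\delta$
has a solution $\alpha\in\mcD^c_\grs$ if and only if
$a\mu_\grs/b\in\mcL(T_\grs)$.
\item The ideal $e_\grs\mcJ_G$ consists of the functions vanishing on
the zero divisor of $\mu_\grs$ and on the $Y_M$ with $M$ not conjugate
to $M_\grs$. In particular, \cite[Conjecture 1.1]{BK} holds.
\end{enumerate}
\end{corollary}

\subsection{The numerators for general linear groups}
Let $G$ be a product of general linear groups. Then
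$T_\grs=\prod_a(\CC^\times)^{m_a}$ and $W_\grs=\prod_aS_{m_a}$, where
$a$ indexes the inertial classes of supercuspidal representations
$\sigma_a$ occurring in the support, taken separately in each factor. If
$\sigma_a$ has $t_a$ unramified self-twists, the coordinates are
$z_{a,i}=\chi_{a,i}(\varpi)^{t_a}$, with $\varpi$ a uniformizer. Put
$q_a=q^{t_a}$. The denominator found in \cite{BK} is
$$
 \Delta_\grs=\prod_a\prod_{i\ne j}(1-z_{a,i}/z_{a,j}).
$$
Let $\mcW_\grs\subset Z_\grs$ be the ideal of functions vanishing on all
the loci
\begin{equation}\label{E:wheel}
 z_{a,i}=z_{a,j}=q_a^{\pm1}z_{a,k},\qquad i,j,k\text{ distinct}.
\end{equation}

\begin{theorem}\label{T:GL}
For a product of general linear groups, multiplication by $\Delta_\grs$
is an isomorphism
$$
 \mcD^c_\grs\xrightarrow{\ \sim\ }\mcW_\grs\,\delta .
$$
\end{theorem}

Thus the inclusion $\Delta_\grs\mcD_\grs^c\subset Z_\grs\delta$ of
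\cite{BK} is an equality exactly when all $m_a\leq2$.

\begin{remark}
Outside type $A$, conditions in codimension at most two do not suffice.
On the unramified component of split $\mathrm{SO}(7)$, the function
$\prod_{i=1}^3(1-q^{-1/2}z_i)^{-1}(1-q^{-1/2}z_i^{-1})^{-1}$ satisfies
\eqref{E:log} in codimensions one and two. It violates \eqref{E:log} at
$z_1=z_2=z_3=q^{1/2}$, where $\mu_\grs$ has order zero.
\end{remark}

\subsection{Sketch of the proof of Theorem~\ref{T:main}}
Bounded distributions are spanned by distributions induced from
truncated characters. This goes back to Clozel \cite{Cl}, Dat
\cite{Dat} and He \cite{He1,He2}; compare \cite[Theorem 5.3]{BK}. The
cuspidal parts of their Jacquet modules are expansions of rational
functions, and these form the symbol. Taking residues, as in
\cite{Hei,Op}, reduces the theorem to a statement at a single cuspidal
support, Theorem~\ref{T:local}.

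The main difficulty is to show that every residue allowed by
\eqref{E:log} comes from a virtual representation. We prove that a
Jantzen-type sum multiplies residues by a logarithmic derivative of
$\mu$. Euler's identity then expresses $(\ord\mu)\psi$, for any allowed
residue $\psi$, through such sums. By \eqref{E:log} we may divide by
$\ord\mu$.

This last step is modelled on the Casimir argument of Gabber--Kac
\cite{GK} and on the flag forms of Schechtman--Varchenko \cite{SV}. The
passage from cones to fractions is that of Brion--Vergne \cite{BV}.
Conditions like \eqref{E:wheel}, and the filtration by strings used for
Theorem~\ref{T:GL}, come from the theory of Feigin--Odesskii shuffle
algebras \cite{FHHSY,Neg}. For the link between those algebras and
traces of affine Hecke categories, see \cite{GN}.

\subsection{Outline of the paper}
Section~\ref{S:log} contains the algebra of logarithmic functions.
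Section~\ref{S:virtual} proves the statement at one cuspidal support.
Theorem~\ref{T:main} is proved in Section~\ref{S:main}, and
Theorem~\ref{T:generators} and Corollary~\ref{C:fractions} in
Section~\ref{S:generators}. Section~\ref{S:GL} treats general linear
groups.

\section{Logarithmic functions on root arrangements}\label{S:log}
\subsection{Setup}
Let $\gra_M$ be the real span of the rational characters of $M$. We
identify it with its dual by a $W$-invariant scalar product on
$\gra_{M_0}$. For $M\subset L$ we have an orthogonal decomposition
$\gra_M=\gra_L\oplus\gra_M^L$. Put $d_M^L=\dim\gra_M^L$, and write $H_L$
for the projection of $H$ to $\gra_L$.

By \emph{roots} of $M$ we mean the reduced roots of its split center in
$G$, viewed both as vectors and as linear forms. The intersections of
their kernels, called \emph{flats}, are the $\gra_L$ with $L\supset M$.
If $Q=LU_Q$ is a parabolic subgroup with $L\supset M$, let $\Sigma_M(Q)$
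be the set of roots of $M$ in $U_Q$. Let $\mcP^L(M)$ be the set of
parabolic subgroups of $L$ with Levi factor $M$; we omit $L$ when $L=G$.
For such a $P$ let $\Sigma_0(P)$ be its set of simple roots, and put
$$
 \theta_P=\vol(\Sigma_0(P))^{-1}\prod_{\beta\in\Sigma_0(P)}\beta,
$$
where $\vol$ is the volume of the parallelepiped spanned by a set of
vectors. Let $(\beta^*)$ be the basis of $\gra_M^L$ dual to
$\Sigma_0(P)$. Let $\mathbf c_P$ and $\hc_P$ be the characteristic
functions of the subsets of $\gra_M$ where all $\beta\in\Sigma_0(P)$,
respectively all $\beta^*$, are positive.

For $Q=LU_Q$ and $P=MU_P$ put $Q\circ P=(P\cap L)U_Q$; this parabolic
subgroup has Levi factor $L\cap M$. If $Q$ is maximal, let $e_Q$ be the
unit vector of $\gra_L^G$ on which the roots in $U_Q$ are positive.

\subsection{Residues}
Let $V$ be $\gra_M$ or $\gra_M^G$. Consider a meromorphic germ $\phi$ at
$0\in V_\CC$ with poles only on root hyperplanes. We call it
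\emph{logarithmic} if $\ord_U\phi\geq-\codim U$ for every flat $U$. For
example, a holomorphic germ divided by a product of linearly independent
roots is logarithmic. If an irreducible subvariety $S$ is not a flat and
$U$ is the smallest flat containing it, a logarithmic germ satisfies
\begin{equation}\label{E:nonflat}
 \ord_S\phi\geq\ord_U\phi>-\codim S .
\end{equation}
For a logarithmic $\phi$ and $L\supset M$ define
$$
 \Res_L\phi(u,v)=\lim_{\epsilon\to0}\epsilon^{d_M^L}\phi(u+\epsilon v),
 \qquad u\in\gra_L\cap V,\quad v\in\gra_M^L .
$$
It is nonzero exactly when $\phi$ has order $-d_M^L$ along $\gra_L$.
Note that $\Res_M\phi=\phi$. Let $S_M^L$ be the space of rational
functions on $\gra_M^L$ which are logarithmic for the roots in $L$ and
homogeneous of degree $-d_M^L$.

\begin{lemma}\label{L:residue}
Let $\phi$ be logarithmic.
\begin{enumerate}
\item For general $u$ one has $\Res_L\phi(u,\cdot)\in S_M^L$. If
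$M\subset L'\subset L$ and $\Res_{L'}\phi=0$, then $\Res_{L'}$ also kills
$\Res_L\phi(u,\cdot)$.
\item If $\Res_{L'}\phi=0$ for all $L'\supsetneq L$, then $\Res_L\phi$ is
holomorphic in $u$, and \textup{(1)} holds for all $u$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\phi=f/p$, where $p$ is the product of all roots up to sign and
$f$ is holomorphic. Let $p_L$ be the product of those in $L$, let $N_L$
be its degree, and let $I_L$ be the ideal of $\gra_L$. Being logarithmic
means that $f\in I_L^{N_L-d_M^L}$ for all $L$, and $\Res_L\phi=0$ means
that $f$ lies in the next power. We have
$$
 \Res_L\phi(u,v)=\frac{f_L(u,v)}{p_L(v)\,(p/p_L)(u)},
$$
where $f_L$ is the part of $f$ of degree $N_L-d_M^L$ in $v$. For
$L'\subset L$ the ideal $I_{L'}$ is generated by linear forms in $v$.
Hence $f_L$ lies in every power of $I_{L'}$ containing $f$, which proves
(1). If $L'\supset L$, $d_L^{L'}=1$ and $\Res_{L'}\phi=0$, then
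$f\in I_{L'}^{N_{L'}-d_M^L}$. So $f_L$ vanishes to order at least
$N_{L'}-N_L$ along $u\in\gra_{L'}$. This is the order of $(p/p_L)(u)$,
which proves (2).
\end{proof}

For $\psi\in S_M^G$ and a maximal $Q=LU_Q$ with $L\supset M$, put
$\res_Q\psi=\Res_L\psi(e_Q,\cdot)\in S_M^L$. We regard it as a function
on $\gra_M^G$ by projection. For the opposite subgroup $\bar Q$ we have
$\res_{\bar Q}=-\res_Q$.

\begin{lemma}\label{L:Euler}
Let $M\ne G$. For $\psi\in S_M^G$ and a linear form $\ell$ on $\gra_M^G$,
$$
 2\,\ell\,\psi=\sum_{Q\supset M\ \mathrm{maximal}}\ell(e_Q)\res_Q\psi .
$$
In particular, $\psi$ is determined by the functions $\res_Q\psi$.
\end{lemma}
\begin{proof}
By \eqref{E:nonflat}, applied in $\gra_M^L$, the function $\res_Q\psi$
is logarithmic on $\gra_M^G$ and has residues only along flats
containing $e_Q$. Hence the difference $\eta$ of the two sides is
logarithmic, homogeneous of degree $1-d_M^G$, and has no residue along a
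flat of dimension at most $1$. Suppose $\eta\ne0$, and take a minimal
flat $U$ along which it has a nonzero residue. By
Lemma~\ref{L:residue}(2) this residue is holomorphic in $u\in U$. But it
is homogeneous in $u$ of degree $1-\dim U<0$, a contradiction.
\end{proof}

\subsection{Sums over chambers}
For $P\in\mcP(M)$ the definitions give
\begin{equation}\label{E:restheta}
 \Res_L\theta_P^{-1}(u,v)=
 \begin{cases}\theta_Q(u)^{-1}\theta_{P\cap L}(v)^{-1}
   &\text{if }P\subset Q\in\mcP(L),\\
  0&\text{if there is no such }Q.\end{cases}
\end{equation}

\begin{lemma}\label{L:cones}
Let $B$ be a linearly independent set of roots of $M$. Then
$$
 \sum_{P\in\mcP(M),\ B\subset\Sigma_M(P)}\theta_P^{-1}=
 \begin{cases}\vol(B)\big/\prod_{\beta\in B}\beta&\text{if }|B|=d_M^G,\\
 0&\text{if }|B|<d_M^G.\end{cases}
$$
\end{lemma}
\begin{proof}
We use induction on $d=d_M^G$, the case $d=0$ being trivial. By
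Lemma~\ref{L:Euler} it suffices to apply each $\res_Q$. Let $B'$ be the
set of roots of $B$ lying in $L$. By \eqref{E:restheta}, the left side
gives the analogous sum for $(L,B')$ multiplied by
$$
 \one[B\setminus B'\subset\Sigma_M(Q)]
   -\one[B\setminus B'\subset\Sigma_M(\bar Q)].
$$
This product vanishes unless $|B'|=d-1$ and $B=B'\sqcup\{\beta_0\}$. In
that case it equals
$\operatorname{sgn}\beta_0(e_Q)\vol(B')/\prod_{B'}\beta$. The right side
gives the same, since $\vol(B)=|\beta_0(e_Q)|\vol(B')$.
\end{proof}

\section{Virtual characters with a given cuspidal support}\label{S:virtual}
\subsection{Some notation}\label{SS:mu}
Define $\mathbf h_M:M\to\gra_M$ by $|\xi(m)|=e^{-(\xi,\mathbf h_M(m))}$
for rational characters $\xi$. Its image is a lattice $\Lambda_M$, and
$X(M)$ is the character group of $\Lambda_M$. For $M\subset L$ the
projection $\Lambda_M\to\Lambda_L$ is onto. Put
$\chi_\lambda(H)=e^{-(\lambda,H)}$.

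We write $i_P$ and $r_P$ for normalized induction and restriction. On
Grothendieck groups $i_P$ depends only on the Levi factor $M$, and is
written $i_M$. Let $I(G)\subset R(G)$ be the span of the properly
induced representations, and put $\overline R(G)=R(G)/I(G)$. We call
$x\in\Omega(G)$ \emph{essentially unitary} if some twist of $x$ by
$X(G)$ is represented by a unitary supercuspidal representation. We use
freely the geometric lemma \cite{BZ}, Casselman's criteria, and the fact
that standard modules form a basis of $R(G)$; see \cite{Ren}.

We recall the properties of the standard intertwining operators
$J_{P'|P}$ from \cite[Chapters IV--V]{Wal}. For adjacent $P,P'\in\mcP(M)$
separated by a root $\beta$, the operator $J_{P|P'}J_{P'|P}$ is a scalar
$\mu_\beta^{-1}$ on each irreducible representation in general position.
The function $\mu_\beta=\mu_{-\beta}$ depends only on the cuspidal
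support $y=(M',\sigma)$: it is the product of the $\mu_\gamma(\sigma)$
over the roots $\gamma$ of $M'$ restricting to positive multiples of
$\beta$. The function $\lambda\mapsto\mu_\beta(y\chi_\lambda)$ is a
nonzero meromorphic function of $\beta(\lambda)$. By definition
$\mu_M^L=\prod\mu_\beta$, over the roots in $L$ up to sign. Up to a
nonzero constant,
\begin{equation}\label{E:product}
 J_{P''|P'}J_{P'|P}=J_{P''|P}
 \prod_{\beta\in\Sigma_M(P)\cap\Sigma_M(P'')\cap\Sigma_M(\bar P')}
 \mu_\beta^{-1}.
\end{equation}
This holds for general twists of any representation of finite length,
with $\mu_\beta$ acting through the Bernstein center of $M$. Indeed, the
operators are functorial, and such a representation is a subquotient of
a sum of representations induced from infinitesimal families
$\sigma\otimes\OO(X(M'))/\mathfrak m^k$.

Let $n_\beta(y)$ be the order of the pole of $\mu_\beta(y\chi_\lambda)$
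at $\lambda=0$; it is negative at a zero. Put
$$
 n^L(y)=\sum_{\pm\beta\text{ in }L}n_\beta(y)=-\ord_{yX(L)}\mu_M^G ,
$$
with one term for each pair $\pm\beta$. If $y=(M',\sigma)$, then
$n^G(\sigma)=n^M(\sigma)+n^G(y)$.

\subsection{Supports of elliptic representations}
Let $\rho$ be a unitary square-integrable representation of a Levi
subgroup $L$, with cuspidal support $(M',\sigma)$. Let $W_\rho$ be its
stabilizer in $N_W(L)/W^L$. We need two facts.
\begin{enumerate}
\item[(a)] One has $n^L(\sigma)=d_{M'}^L$ \cite[Corollaire 8.6]{Hei}.
\item[(b)] The $\mu_\beta$ have no pole at $\rho$. The roots with
$\mu_\beta(\rho)=0$ form, up to scaling, a root system, whose Weyl group
$W^0_\rho$ is a normal subgroup of $W_\rho$. One has
$\dim\End(i_L\rho)=[W_\rho:W_\rho^0]$ \cite{Sil1,Sil2}.
\end{enumerate}

\begin{proposition}\label{P:positive}
Let $x\in\Omega(G)$ satisfy $\overline R_x(G)\ne0$.
\begin{enumerate}
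\item If $x$ is not essentially unitary, then $n^G(y)>0$ for every
$y\in\Omega(M)$ over $x$ which is essentially unitary for $M$.
\item The essentially unitary such $x$ in one component form finitely
many $X(G)$-orbits.
\end{enumerate}
\end{proposition}
\begin{proof}
After a twist, $\overline R_x(G)$ is spanned by irreducible tempered
representations. So some $i_L\rho$ as above has a summand with support
$x$ which is not in $I(G)$.

We claim that $W_\rho^0=1$ and that $W_\rho$ fixes no nonzero vector of
$\gra_L^G$. If $W^0_\rho\ne1$, let $v$ be the sum of the unit vectors
along its positive roots. If $W^0_\rho=1$ and the claim fails, let $v$
be a nonzero fixed vector. In both cases $v$ is regular for $W_\rho^0$,
and $W_\rho=W_\rho^0\rtimes\operatorname{Stab}(v)$. Let $L'\ne G$ be the
Levi subgroup whose roots are those orthogonal to $v$. By (b), the
injection $\End(i_L^{L'}\rho)\to\End(i_L\rho)$ is bijective. Every
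irreducible summand of $i_L\rho$ is then induced from $L'$, a
contradiction.

By the claim, no $\mu_\beta$ has a zero or pole at $\rho$, so
$n^G(\sigma)=d^L_{M'}$ by (a). In case (1) we have $M'\ne L$, so
$n^G(\sigma)>0$. Replacing $\sigma$ by a conjugate representing $y$, we
have $n^M(\sigma)\leq0$ by (b), and hence $n^G(y)>0$. In case (2) we have
$\rho=\sigma$. By the claim, $\sigma X(G)$ is a component of the fixed
locus of $W_\sigma$ on $\sigma X(M')$, and there are finitely many such
components.
\end{proof}

\subsection{The cuspidal projection}\label{SS:cuspidal}
The next argument is the one used for weights of Hecke algebra modules
in \cite[Section 4.4]{BC}; see also \cite{Mac}.

\begin{lemma}\label{L:nonunitary}
If $x$ is not essentially unitary, then $C_x(G)=0$.
\end{lemma}
\begin{proof}
Let $0\ne\pi\in C_x(G)$; we may assume that the central character is
unitary. Expand $\pi$ in standard modules $i_Q(\tau\chi_\nu)$, with
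$Q=LU_Q$ standard, $\tau$ tempered and $\nu\in\gra_L^G$ strictly
dominant. Take a term with $|\nu|$ maximal. For any term
$(Q',\tau',\nu')$, the real central exponents of
$r_{\bar Q}i_{Q'}(\tau'\chi_{\nu'})$ have the form $(w\nu'+\xi)_L$, where
$\xi$ is a nonnegative combination of roots in $U_{\bar Q}$. If such an
exponent equals $\nu$, then $|\nu|^2\leq(\nu,w\nu')$. This forces
$\nu'=\nu$, $Q'=Q$ and $w\in W^L$. So the part of $r_{\bar Q}\pi$ with
exponent $\nu$ is a nonzero combination of representations
$\tau'\chi_\nu$. Hence $Q=G$, and all constituents of $\pi$ are tempered.

The involution $\sum_Q(-1)^{d_L^G}i_Qr_Q$, summed over standard $Q$,
fixes $\pi$. By \cite{Aub} it sends an irreducible $\pi_1$ to
$\pm\pi_2$, where $\pi_2$ is irreducible and $r_P\pi_2=r_{\bar P}\pi_1$
at the supercuspidal level. Thus the real exponents of a constituent of
$\pi$ along $P$ lie both in the cone spanned by the roots of $P$ and in
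its negative. They vanish, so $x$ is unitary.
\end{proof}

\begin{proposition}\label{P:projection}
If $x$ is essentially unitary, then $R_x(G)=C_x(G)\oplus I_x(G)$.
\end{proposition}

We prove this by induction on the rank. Once it is known for $M$, let
$$
 \pr=\sum_y\pr_y:R(M)\longrightarrow C(M)=\bigoplus_yC_y(M)
$$
be the projection which kills $I(M)$ and the $R_y(M)$ with $y$ not
essentially unitary. It commutes with twists and with conjugation. For
$P\in\mcP(M)$ the geometric lemma gives
\begin{equation}\label{E:Mackey}
 \pr r_P\,i_L\tau=\sum_{w\in W/W^L,\ wL\supset M}\pr r_{P\cap wL}(w\tau).
\end{equation}
For $\pi\in R(G)$ define
$$
 \Lap_{M,y}(\pi)=\sum_{P\in\mcP(M)}\theta_P^{-1}\pr_y(r_P\pi)
 \ \in\ S_M^G\otimes C_y(M).
$$
We write $\Lap^L$ for the same construction in a Levi subgroup $L$.

\begin{lemma}\label{L:kernel}
Assume Proposition~\ref{P:projection} for proper Levi subgroups.
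\begin{enumerate}
\item If $\pi\in I(G)$, or if $\pi\in R_x(G)$ with $x$ essentially
unitary, then $\Lap_{M,y}(\pi)=0$ for all $M\ne G$.
\item If $\Lap_{M,y}(\pi)=0$ for all $M\ne G$ and all $y$, then
$\pi\in C(G)+I(G)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\pi\in I(G)$, use \eqref{E:Mackey} and apply Lemma~\ref{L:cones} to
the simple roots of each element of $\mcP^{wL}(M)$. Now let $\pi$ be
irreducible with unitary support. Then $\pi$ and all constituents of its
Jacquet modules are unitary, hence equal to their Hermitian duals.
Casselman's duality gives $r_P\pi=r_{\bar P}\pi$ in $R(M)$. Applying this
in Levi subgroups, we get $r_P\pi=r_{P'}\pi$ for adjacent $P,P'$, and so
for all $P,P'\in\mcP(M)$. Lemma~\ref{L:cones} with $B=\emptyset$
finishes (1).

For (2) we use a variant of the operator $A$ of \cite{BDK}. Let
$\epsilon_Q$ be the mean of $\hc_Q$ for the standard Gaussian measure,
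and put
$$
 A\pi=\sum_{Q\text{ standard}}(-1)^{d_L^G}\epsilon_Q\,i_Lr_Q\pi
 \ \in\ \pi+I(G).
$$
Let $M\ne G$ and $P\in\mcP(M)$. By \eqref{E:Mackey}, $\pr r_PA\pi$ is the
Gaussian mean on $\gra_M^G$ of
\begin{align*}
 f(H)&=\sum_{Q\supset M}(-1)^{d_L^G}\,\hc_Q(H)\pr r_{Q\circ P}\pi\\
 &=\sum_{P'\in\mcP(M)}\pr r_{P'}\pi
 \prod_{\beta\in\Sigma_0(P')}
 \bigl(\one[\beta\in\Sigma_M(P)]-\one[\beta^*(H)>0]\bigr).
\end{align*}
For $\operatorname{Re}\lambda$ in the chamber of $P$, the integral
$\int f(H)e^{(\lambda,H)}dH$ converges absolutely, term by term, to
$\sum_{P'}\theta_{P'}(\lambda)^{-1}\pr r_{P'}\pi=0$. So $f=0$ almost
everywhere, and $\pr r_PA\pi=0$ for all $P\ne G$. If some proper Jacquet
module of $A\pi$ were nonzero, a minimal one would lie in $C(M)$ and
would be fixed by $\pr$. Hence $A\pi\in C(G)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:projection}]
The lemma gives $R_x=C_x+I_x$. By induction, any $\pi\in I_x$ is a sum
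$\sum_Mi_M\tau_M$ over pairwise nonconjugate proper Levi subgroups, with
$\tau_M\in C(M)$ invariant under $N_W(M)$. By \eqref{E:Mackey},
$\pr r_P\pi$ is a positive multiple of $\tau_M$ for $P\in\mcP(M)$. So
$\pi\in C_x$ implies $\pi=0$.
\end{proof}

Together with Proposition~\ref{P:positive}(2), this shows that $Y_M$ has
finitely many orbits. It also defines $\Lap_{G,x}=\pr_x$. By
Lemma~\ref{L:kernel}, the kernel of the whole family $\Lap=(\Lap_{M,y})$
is exactly $I(G)$.

\subsection{A Jantzen sum formula}
Let $Q=LU_Q$ be maximal and let $\tau$ be an irreducible representation
of $L$. Choose a one-parameter subgroup $t\mapsto\chi^t$ of $X(L)$ in
the direction of $e_Q$. Let $\bO$ be the local ring of $\bK=\CC(t)$ at
$t=1$. A subscript $\bO$ or $\bK$ denotes extension of scalars followed
by the twist by $\chi^t$.

The operator $J=J_{\bar Q|Q}$ is an isomorphism
$i_Q\tau_\bK\to i_{\bar Q}\tau_\bK$, and $J^{\pm1}$ have poles of bounded
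order. For two commensurable stable $\bO$-lattices put
$[A:B]=[A/A\cap B]-[B/A\cap B]$. This index is additive in chains of
lattices and along filtrations, and it commutes with $r_P$. Define
$$
 \Jan_Q(\tau)=[\,i_{\bar Q}\tau_\bO:J\,i_Q\tau_\bO\,]\in R(G),
$$
and extend linearly to $R(L)$. For $M\subset L$ and $y\in\Omega(M)$ put
$$
 \kappa_{Q,y}=\sum_{\beta\in\Sigma_M(Q)}n_\beta(y)\frac{\beta(e_Q)}{\beta}.
$$

\begin{proposition}\label{P:Jantzen}
For all $M$ and $y\in\Omega(M)$,
$$
 \Lap_{M,y}(\Jan_Q\tau)=\sum_{w\in W/W^L,\ wL\supset M}
 \kappa_{wQ,y}\,\Lap^{wL}_{M,y}(w\tau).
$$
\end{proposition}
\begin{proof}
Fix $P\in\mcP(M)$. By the geometric lemma, $r_Pi_Q\tau_\bO$ has a
filtration with pieces
$$
 A_w=i^M_{wQ\cap M}\,r_{P\cap wL}(w\tau_\bO),\qquad
 w\in W^M\backslash W/W^L .
$$
Let $\bar A_w$ be the pieces for $\bar Q$. The cuspidal supports in $A_w$
and $\bar A_w$ move with $t$ in the direction $we_Q$. Since $W^L$ is the
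stabilizer of $e_Q$, distinct double cosets give directions which are
distinct modulo $W^M$. Hence over $\bK$ the Bernstein center of $M$
splits both Jacquet modules into the direct sums of their pieces, and
$r_PJ=\bigoplus J_w$. A lattice has index zero relative to the direct sum
of its graded pieces. Therefore
$$
 r_P\Jan_Q\tau=\sum_w[\bar A_w:J_wA_w].
$$

Conjugating $(Q,\tau)$, it suffices to compute $J_1$. Put $N=L\cap M$ and
$\xi=r_{P\cap L}\tau$. The adjunction map $\tau\to i^L_{P\cap L}\xi$
gives
$$
 \gamma_Q:\ i_Q\tau_\bK\longrightarrow i_{Q\circ P}\,\xi_\bK
 \xrightarrow{J_{P\circ Q|Q\circ P}}i_{P\circ Q}\,\xi_\bK
 =i_P(A_1\otimes\bK).
$$
All intertwining operators in this proof involve only roots which are
nonzero on $e_Q$, so they are defined over $\bK$. By Frobenius
reciprocity $\gamma_Q$ corresponds to a map
$r_Pi_Q\tau_\bK\to A_1\otimes\bK$. On functions whose support meets the
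closure of $QP$ only in $QP$, this map is the integral over
$U_P\cap U_{\bar Q}$ which defines the isomorphism of the geometric
lemma. It is therefore the projection onto the piece $w=1$. The same
holds for $\bar Q$.

Two applications of \eqref{E:product} give, up to a constant,
$$
 J_{P\circ\bar Q|\bar Q\circ P}\,J_{\bar Q\circ P|Q\circ P}
 =J_{P\circ\bar Q|P\circ Q}\,J_{P\circ Q|Q\circ P}\ j,
 \qquad j=\prod_{\beta\in\Sigma_N(Q)\cap\Sigma_N(P)}\mu_\beta^{-1}.
$$
Composing with the adjunction map, we get
$\gamma_{\bar Q}J=i_P(J^Mj)\gamma_Q$, where
$J^M=J_{\bar Q\cap M|Q\cap M}$ is the intertwining operator for $M$. Thus
$J_1=J^Mj$ up to a constant. This operator respects a composition series
of $\xi$, so the index is a sum over the irreducible constituents $\xi'$
of $\xi$. On each of them $j$ is a scalar in $\bK^\times$.

Suppose $N\ne M$. We claim that $\pr$ kills the contribution of $\xi'$.
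This is clear unless $i_N^M\xi'$ has essentially unitary support. In that
case we may assume, after a twist by $X(M)$, that $\xi'$ is unitary. For
general $t$ with $|t|=1$, the adjoint of $J^M$ is
$J_{Q\cap M|\bar Q\cap M}$, so $J^M$ is a scalar multiple of a unitary
operator. Its leading coefficient at $t=1$ is then invertible. The
contribution is thus a multiple of $i_N^M\xi'$, which proves the claim.

If $N=M$, then $J^M=1$, and a constituent $\xi'$ with support $y$
contributes $\xi'$ times the valuation of $j(y\chi^t)$. Summing over $w$,
we obtain
$$
 \pr_yr_P\Jan_Q\tau=\sum_{w\in W/W^L,\ wL\supset M}\
 \sum_{\beta\in\Sigma_M(wQ)\cap\Sigma_M(P)}
 n_\beta(y)\pr_yr_{P\cap wL}(w\tau).
$$
Multiply by $\theta_P^{-1}$ and sum over $P$. For $P'\in\mcP^{wL}(M)$ and
$\beta\in\Sigma_M(wQ)$, apply Lemma~\ref{L:cones} to
$B=\Sigma_0(P')\cup\{\beta\}$. It shows that the sum of $\theta_P^{-1}$
over the $P$ with $P\cap wL=P'$ and $\beta\in\Sigma_M(P)$ is
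$\theta_{P'}^{-1}\beta(e_{wQ})/\beta$. The formula follows.
\end{proof}

\subsection{The image of $\Lap$}
For $x\in\Omega(G)$ consider families $\psi_{M,y}\in S_M^G\otimes C_y(M)$,
indexed by all $M$ and all $y\in\Omega(M)$ over $x$. Let $\mcS_x(G)$ be
the space of $W$-equivariant such families which satisfy
\begin{equation}\label{E:allowed}
 \Res_L\psi_{M,y}=0\quad\text{whenever }L\supsetneq M\text{ and }n^L(y)\leq0 .
\end{equation}
For a flag $\bQ=(Q_1,\dots,Q_k)$ put $\kappa_{\bQ,y}=\prod_i\kappa_{Q_i,y}$,
where $\kappa_{Q_i,y}$ is formed in the group $L_i$.

\begin{theorem}\label{T:local}
The map $\Lap$ induces an isomorphism $\overline R_x(G)\simeq\mcS_x(G)$.
Moreover, $\mcS_x(G)$ consists exactly of the families
\begin{equation}\label{E:flags}
 \psi_{M,y}=\sum_{\bQ\text{ from }M\text{ to }G}\kappa_{\bQ,y}\,c_{\bQ,y},
\end{equation}
where $c_{\bQ,y}\in C_y(M)$ is a $W$-equivariant family.
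\end{theorem}
\begin{proof}
Injectivity is already known. We prove three inclusions in a cycle.

First, $\Lap(R_x(G))\subset\mcS_x(G)$. By \eqref{E:restheta},
$$
 \Res_L\Lap_{M,y}(\pi)=\sum_{Q\in\mcP(L)}\theta_Q^{-1}\Lap_{M,y}^L(r_Q\pi).
$$
So it suffices to prove
\begin{equation}\label{E:vanish}
 \Lap^L_{M,y}=0\quad\text{if }L\ne M\text{ and }n^L(y)\leq0 .
\end{equation}
Suppose $\Lap^L_{M,y}\ne0$, and let $x'\in\Omega(L)$ be the image of $y$.
Then $y$ is essentially unitary by Lemma~\ref{L:nonunitary}. By
Lemma~\ref{L:kernel}(1), $\overline R_{x'}(L)\ne0$ and $x'$ is not
essentially unitary. Proposition~\ref{P:positive}(1) gives $n^L(y)>0$.

Second, every $\psi\in\mcS_x(G)$ has the form \eqref{E:flags}. Let
$M\ne G$. Apply Lemma~\ref{L:Euler} with $\ell=\beta$, multiply by
$n_\beta(y)/\beta$, and sum over the roots up to sign. This gives
$$
 2n^G(y)\,\psi_{M,y}=\sum_{Q\supset M\text{ maximal}}
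 \kappa_{Q,y}\res_Q\psi_{M,y}.
$$
By \eqref{E:allowed} with $L=G$, either $n^G(y)>0$ or $\psi_{M,y}=0$. By
Lemma~\ref{L:residue}(1), the family $\res_Q\psi$ satisfies
\eqref{E:allowed} for the Levi factor of $Q$. Iterating, we get
\eqref{E:flags} with
\begin{equation}\label{E:coefficients}
 c_{\bQ,y}=\frac{\res_{Q_1}\cdots\res_{Q_k}\psi_{M,y}}
                {\prod_{i=1}^k2n^{L_i}(y)},
\end{equation}
read as $0$ if some $n^{L_i}(y)\leq0$. This family is equivariant.

Third, every family \eqref{E:flags} lies in the image of $\Lap$. We use
induction on the rank. Fix a standard maximal $Q=LU_Q$. Keep the flags
with $Q_k=Q$ and remove their last step. This gives families of the form
\eqref{E:flags} for $L$, whose sum is $\Lap^L(\tau_Q)$ for some
$\tau_Q\in R(L)$ supported over $x$. Let $c\in C_x(G)$ be the coefficient
of the flag of length zero. By Proposition~\ref{P:Jantzen} and
equivariance, $\psi=\Lap\bigl(c+\sum_Q\Jan_Q\tau_Q\bigr)$.
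\end{proof}

\section{Proof of the main theorem}\label{S:main}
\subsection{Truncated characters}
Let $\overline\mcH_G=\mcH_G/[\mcH_G,\mcH_G]$, and let $\Theta_\pi$ be the
character of $\pi$. Induction $i_L$ of invariant distributions is the
transpose of the constant term $\bar r_L:\overline\mcH_G\to\overline\mcH_L$.
It satisfies $i_L\Theta_\tau=\Theta_{i_L\tau}$, and
$u\,i_L\alpha=i_L(u|_L\,\alpha)$ for a locally constant class function
$u$. A function on $\Lambda_L$ is viewed as a function on $L$ through
$\mathbf h_L$. We use the following results, which hold in any
characteristic.
\begin{enumerate}
\item[(A)] (Trace Paley--Wiener theorem and spectral density
\cite{BDK,HL}.) Traces identify $\overline\mcH_G$ with the space of linear
forms on $R(G)$ which are supported on finitely many components and are
regular on each family $\chi\mapsto i_L(\tau\chi)$.
\item[(B)] (Newton strata \cite{He1}, \cite[Theorems A and B]{He2}.) The
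group $G$ is partitioned into open invariant sets $G(\nu)$, indexed by
dominant $\nu\in\gra_{M_0}$, each bounded modulo conjugation. For any
Levi subgroup $L$, the set $L\cap G(\nu)$ is the union of the $L(\nu')$
with $\nu'\in W\nu$. For $\nu\in\gra_G$ one has
$G(\nu)=G_c\cap\mathbf h_G^{-1}(\nu)$, where $G_c$ is the set of elements
compact modulo the center. Let $Q=LU_Q$ be the standard parabolic
subgroup defined by $\nu$. There is a surjection $\bar i_\nu$ from the
classes in $\overline\mcH_L$ supported on $L(\nu)$ onto the classes in
$\overline\mcH_G$ supported on $G(\nu)$, such that
$\Theta_\pi(\bar i_\nu f)=\Theta_{r_Q\pi}(f)$.
\item[(C)] (Howe finiteness \cite{He1}.) The invariant distributions
supported in the conjugates of a fixed compact set have
finite-dimensional restriction to the functions bi-invariant under a
fixed compact open subgroup.
\end{enumerate}

The next formulas are due to Casselman and Clozel \cite{Cl}. We include
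a proof which does not use local integrability of characters.

\begin{lemma}
With $\nu$ and $Q$ as in \textup{(B)},
\begin{align}
 \one_{G(\nu)}\Theta_\pi&=i_L(\one_{L(\nu)}\Theta_{r_Q\pi}),\label{E:Casselman}\\
 \one_{G_c}\Theta_\pi&=\sum_{P=MU_P\text{ standard}}(-1)^{d_M^G}\,
 i_M(\hc_P\,\Theta_{r_P\pi}).\label{E:Clozel}
\end{align}
\end{lemma}
\begin{proof}
Both sides of \eqref{E:Casselman} are supported on $G(\nu)$. It suffices
to show, for $h=\bar i_\nu f$, that the part of $\bar r_Lh$ on which
$\mathbf h_L=\nu$ equals $f$. We have
$\Theta_{\tau\chi}(\bar r_Lh)=\Theta_{r_Qi_L(\tau\chi)}(f)$. As a function
of $\chi\in X(L)$, the term of the geometric lemma indexed by $w$ is a
multiple of $\chi((w^{-1}\nu)_L)$, because $f$ is supported on $L(\nu)$.
Now $(w^{-1}\nu)_L=\nu$ only for $w\in W^L$. So the coefficient of
$\chi(\nu)$ is $\Theta_\tau(f)$, and (A) gives the assertion.

Summing \eqref{E:Casselman} over $\nu$ gives
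$\Theta_\pi=\sum_Qi_L(\mathbf c_Q\one_{L_c}\Theta_{r_Q\pi})$. Substitute
this formula, for each group $M$, into the right side of
\eqref{E:Clozel}. The result follows from Langlands' identity:
$\sum_{P\supset Q}(-1)^{d_M^G}\mathbf c_{Q\cap M}\hc_P=0$ for $Q\ne G$;
see \cite[Section 2]{A1}.
\end{proof}

For $\tau\in R(L)$ and a finitely supported function $g$ on $\Lambda_L$,
put
$$
 D(L,\tau,g)=i_L(g\one_{L_c}\Theta_\tau).
$$
By (B), this distribution is bounded.

\begin{proposition}\label{P:span}
The space $\mcD_\grs^c$ is spanned by the $D(L,\tau,g)$ with $\tau$
supported over $\grs$. It is stable under $Z_\grs$.
\end{proposition}
\begin{proof}
The value of $i_M(f\Theta_\tau)$ on $h$ depends only on the function
$\chi\mapsto\Theta_{i_M(\tau\chi)}(h)$. So \eqref{E:Clozel} shows that
$e_\grs$ fixes the stated distributions. By \eqref{E:Casselman} and (A),
the operators $e_\grs$ and $\one_{G(\nu)}$ then commute on
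$\overline\mcH_G$. A bounded distribution is supported on finitely many
strata. Hence an element of $\mcD^c_\grs$ is a finite sum of functionals
on the spaces $\one_{G(\nu)}e_\grs\overline\mcH_G$. These spaces are
finite dimensional by (C), because a distribution fixed by $e_\grs$ is
determined at one sufficiently small level. By (A) their duals are
spanned by characters, and \eqref{E:Casselman} proves the first
assertion.

Induction is compatible with the centers, so for the second assertion we
need only treat $zD(G,\pi,g)$. For $y\in\Omega(M)$ write
$z(y\chi)=\sum_{X\in\Lambda_M}m_y(X)\chi(X)$. If $y$ maps to
$y'\in\Omega(L)$, then $m_{y'}$ is the pushforward of $m_y$. For
$\tau\in R_y(M)$, multiplying $i_M(f\Theta_\tau)$ by $z$ replaces $f(H)$
by $\sum_Xm_y(X)f(H+X)$. We apply this to each term of \eqref{E:Clozel},
multiplied by $g$. By \cite[Section 2]{A1},
$$
 \hc_P(H+X)=\sum_{Q\supset P}(-1)^{d_L^G}\,\hc_{P\cap L}(H)\,
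 \Gamma'_Q(H_L,-X_L),
$$
where $\Gamma'_Q$ has compact support modulo $\gra_G$ in its first
variable. Summing over $P$ first and using \eqref{E:Clozel} for $L$, we
get
$$
 zD(G,\pi,g)=\sum_{Q\text{ standard}}\ \sum_{y'\in\Omega(L)}
 D\bigl(L,(r_Q\pi)_{y'},g_{Q,y'}\bigr).
$$
Here $g_{Q,y'}(H)=\sum_Xm_{y'}(X)g(H_G+X_G)\Gamma'_Q(H,-X)$ has finite
support.
\end{proof}

\subsection{The symbol of a distribution}
Let $Y$ be $Y_M$ or $X(M)$. For $u\in\OO(Y)$ let $\int_Yu$ be the sum,
over the components of $Y$, of the integrals of $u$ over an orbit of the
unitary characters. We use the Euclidean measure on $i\gra_M$ divided by
$(2\pi)^{\dim\gra_M}$; the choice of orbits does not matter.

Let $\mcC$ be a vector bundle on $Y$ and let $\ell$ be a linear form on
the regular sections of $\mcC^*$. We say that a rational section $\phi$
of $\mcC$ is the \emph{density} of $\ell$ if there is a non-zero-divisor
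$p\in\OO(Y)$ such that $p\phi$ is regular and
$$
 \ell(pb)=\int_Y\langle b,p\phi\rangle\qquad\text{for all }b .
$$
The pairing on the right is nondegenerate. Hence a density is unique if
it exists, and it depends $\OO(Y)$-linearly on $\ell$. A form which
factors through restriction to a nowhere dense closed subset has density
zero.

A function $f$ on $\Lambda_M$ is a linear form on
$\OO(X(M))=\CC[\Lambda_M]$, and we write $\hat f$ for its density. If $f$
has finite support, then $\hat f(\chi)=v_M\sum_Hf(H)\chi(H)^{-1}$, where
$v_M$ is the covolume of $\Lambda_M$.

Let $P\in\mcP(M)$ and let $b$ be a regular section of $\mcC_M^*$. By
\eqref{E:Mackey} and (A) there is a unique $h_{P,b}\in\overline\mcH_G$
with
$$
 \Theta_\pi(h_{P,b})=\sum_{y\in Y_M}\langle b(y),\pr_yr_P\pi\rangle
 \qquad(\pi\in R(G)).
$$
For an invariant distribution $\alpha$, define $\symb(\alpha)_M$ to be
the density of $b\mapsto\alpha(h_{P,b})$, provided that it exists and is
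independent of $P$. Since $h_{P,zb}=z*h_{P,b}$, the symbol is
$Z_\grs$-linear.

\begin{lemma}\label{L:packet}
Let $\tau\in R(L)$ be supported over $\grs$, and let $f$ be a function on
$\Lambda_L$ which has a density. Then
$\symb\,i_L(f\Theta_\tau)=\sum_{w\in W/W^L}w\phi$, where $\phi$ is the
rational section of $\mcC_L$ given by
$$
 \phi(y)=\sum_{\chi\in X(L)}\hat f(\chi)\pr_y(\tau\chi).
$$
\end{lemma}
\begin{proof}
The value of the distribution on $h_{P,b}$ is obtained by applying $f$ to
$\chi\mapsto\Theta_{i_L(\tau\chi)}(h_{P,b})$. Expand by \eqref{E:Mackey}.
A term with $wL\ne M$ involves $b$ only on finitely many $X(wL)$-orbits,
so it has density zero. A term with $wL=M$ has density $w\phi$, because
the orbit maps $X(M)\to Y_M$ are finite coverings which locally preserve
the measure.
\end{proof}

By the Plancherel formula \cite[Th\'eor\`eme VIII.1.1]{Wal},
$e_\grs\delta$ is a finite sum of distributions $i_L(f\Theta_\rho)$, with
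$\rho$ square-integrable and $\hat f(\chi)$ a positive multiple of
$\mu_L^G(\rho\chi)$. If $\rho$ is not supercuspidal, its support is not
essentially unitary, so $\pr(\rho\chi)=0$. This proves the last assertion
of Theorem~\ref{T:main}.

\subsection{Symbols of truncated characters}
Near $y\in Y_M$ we use the chart $\lambda\mapsto y\chi_\lambda$, and we
trivialize $\mcC_M$ by twisting. The flat $\gra_L$ corresponds to the
orbit $yX(L)$. By \eqref{E:nonflat}, a rational section lies in $\mcL_M$
if and only if it is logarithmic in every chart and its residue along
$yX(L)$ vanishes whenever $L\ne M$ and $n^L(y)\leq0$.

Fix $L$ and $g$ as above. For $P\in\mcP^L(M)$ define a function on
$\Lambda_M$ by
$$
 f_P(H)=(-1)^{d_M^L}\,\hc_P(H)\,g(H_L).
$$

\begin{lemma}\label{L:lattice}
The function $f_P$ has a density, which is logarithmic on $X(M)$. Its
residue along a coset of $X(L')$ vanishes unless $L'\subset L$, the coset
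is $X(L')$ itself, and $P\subset Q\in\mcP^L(L')$. In that case the residue
is $\hat f_Q\,\theta_{P\cap L'}^{-1}$.
\end{lemma}
\begin{proof}
For $\beta\in\Sigma_0(P)$ choose a positive multiple
$b_\beta\in\Lambda_M$ of $\beta$. Let $B$ be the set of $H\in\Lambda_M$
whose projection to $\gra_M^L$ lies in $\sum(0,1]\,b_\beta$. Summing
geometric series gives
$$
 \hat f_P(\chi)=v_M\,
 \frac{\sum_{H\in B}g(H_L)\chi(H)^{-1}}
      {\prod_\beta\bigl(\chi(b_\beta)^{-1}-1\bigr)} .
$$
This function is logarithmic. It can have a residue along a coset of
$X(L')$ only if some of the $b_\beta$ form a basis of $\gra_M^{L'}$ and
the coset is trivial on the lattice $\Lambda'$ which they span. The first
condition means that $Q$ exists. The projections of the remaining
$b_\beta$ may be used to compute $\hat f_Q$. The set $B$ then projects
onto the analogous set for $Q$, and each fiber is a set of
representatives modulo $\Lambda'$ for a coset of
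$\Lambda''=\Lambda_M\cap\gra_M^{L'}$.

So the numerator vanishes on our coset unless the coset is trivial on
$\Lambda''$, that is, equals $X(L')$. On $X(L')$ it is
$[\Lambda'':\Lambda']$ times the numerator for $Q$. Finally,
$v_M[\Lambda'':\Lambda']$ is $v_{L'}$ times the covolume of $\Lambda'$,
which gives the stated residue.
\end{proof}

Let $\tau\in R(L)$ be supported over $\grs$. By \eqref{E:Clozel} and
Lemma~\ref{L:packet}, $\symb D(L,\tau,g)=\sum_{w\in W/W^L}w\phi$, where
$\phi_M=0$ for $M\not\subset L$ and otherwise
$$
 \phi_M(y)=\sum_{P\in\mcP^L(M)}\ \sum_{\chi\in X(M)}
 \hat f_P(\chi)\pr_y\bigl((r_P\tau)\chi\bigr).
$$
By Lemma~\ref{L:lattice}, $\phi_M$ is logarithmic and $\Res_{L'}\phi_M=0$
for $L'\not\subset L$. For $L'\subset L$, at a general point $y$ of an
$X(L')$-orbit,
\begin{equation}\label{E:ressymbol}
 \Res_{L'}\phi_M(y)=\sum_{Q\in\mcP^L(L')}\ \sum_{\chi\in X(L')}
 \hat f_Q(\chi)\Lap^{L'}_{M,y}\bigl((r_Q\tau)\chi\bigr).
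\end{equation}
By \eqref{E:vanish} this is zero when $L'\ne M$ and $n^{L'}(y)\leq0$. With
Proposition~\ref{P:span}, we obtain a homomorphism of $Z_\grs$-modules
$\symb:\mcD_\grs^c\to\mcL_\grs$.

\subsection{End of the proof of Theorem~\ref{T:main}}\label{SS:end}
Here rank means semisimple $F$-rank. Let $\mcD^k\subset\mcD_\grs^c$ be
spanned by the $D(L,\tau,g)$ with $L$ of rank at most $k$. Let
$\mcL^k\subset\mcL_\grs$ consist of the $\phi$ such that $\Res_L\phi_M=0$
for all $L$ of rank greater than $k$ and all $M\subset L$, including
$M=L$. These are finite exhaustive filtrations, zero for $k=-1$, and
$\symb(\mcD^k)\subset\mcL^k$.

On each $X(L)$-orbit in $\Omega(L)$ over $\grs$, the spaces
$\overline R_x(L)$ form an equivariant vector bundle. Let $E_k$ be the
direct sum of the spaces of regular sections of these bundles, over all
such orbits and all $L$ of rank $k$. We construct maps
\begin{equation}\label{E:chain}
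 E_k^W\twoheadrightarrow\mcD^k/\mcD^{k-1}
 \xrightarrow{\ \symb\ }\mcL^k/\mcL^{k-1}\hookrightarrow E_k^W .
\end{equation}

The regular sections of the bundles $R_x(L)$ are spanned by
$$
 [\tau,g]:x\longmapsto\sum_{\chi\in X(L)}\hat g(\chi)(\tau\chi)_x .
$$
The distribution $g\Theta_\tau=\int\Theta_{[\tau,g](x)}\,dx$ depends only
on this section. If $\tau=i_N^L\tau'$ with $N\ne L$, then (B) gives
$D(L,\tau,g)=D(N,\tau',g')\in\mcD^{k-1}$, where $g'$ equals $g$ on
$\Lambda_N\cap\gra_L$ and vanishes elsewhere. So
$[\tau,g]\mapsto D(L,\tau,g)$ defines a surjection
$E_k\to\mcD^k/\mcD^{k-1}$. It is invariant under conjugation by $W$, and
therefore remains surjective on $E_k^W$. This is the first map.

Let $\phi\in\mcL^k$ and let $L$ have rank $k$. The residues
$\Res_L\phi_M$ are supported on finitely many $X(L)$-orbits. By
Lemma~\ref{L:residue} they are regular there, and they form a section
with values in the spaces $\mcS_x(L)$. Theorem~\ref{T:local} identifies
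$\mcS_x(L)$ with $\overline R_x(L)$, compatibly with twists and
conjugation. This gives the last map, which is injective by the
definition of $\mcL^{k-1}$.

By \eqref{E:ressymbol} with $L'=L$, the three steps take $[\tau,g]$ to
$\sum_{w\in W/W^L}w[\tau,g]$. So the composite \eqref{E:chain} multiplies
the component of $E_k^W$ at $L$ by $|W/W^L|$, and it is bijective. Hence
all three maps are bijective for every $k$. This proves
Theorem~\ref{T:main}.\qed

\section{Generators and denominators}\label{S:generators}
\subsection{Proof of Theorem~\ref{T:generators}}
Normalize $\partial_i$ to be the derivative along $-e_{Q_i}$. The $i$th
factor of $\omega_\bQ$ is
$\sum_{\beta\in\Sigma_M(Q_i)}\partial_i\log\mu_\beta$. In the chart at $y$
it equals $\kappa_{Q_i,y}$ plus a holomorphic function. Roots taken from
different factors are linearly independent, so $\omega_\bQ$ is
logarithmic.

Consider its residue at a general point $y$ of an $X(L')$-orbit. The
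$i$th factor has at most a simple pole there, and none unless
$L_i\cap L'\ne L_{i-1}\cap L'$. So the residue vanishes unless there are
$d_M^{L'}$ such indices. In that case the corresponding groups
$Q_i\cap L'$ form a flag $\bQ'$ from $M$ to $L'$. On the roots in
$L_i\cap L'$, the values $\beta(e_{Q_i})$ and $\beta(e_{Q_i\cap L'})$ are
proportional. Hence the residue is a multiple of $\kappa_{\bQ',y}$. It
follows that all residues of $\sum_ww(b\,\omega_\bQ)$ have the form
\eqref{E:flags}. By Theorem~\ref{T:local} they vanish when $L'\ne M$ and
$n^{L'}(y)\leq0$. So these sums lie in $\mcL_\grs$.

Conversely, let $\phi\in\mcL^k$, and let $\bQ$ be a flag from $M$ to a
Levi subgroup $L$ of rank $k$. The points $y\in Y_M$ with
$\kappa_{\bQ,y}\ne0$ form finitely many $X(L)$-orbits. Formula
\eqref{E:coefficients}, applied to $\Res_L\phi$, defines a regular section
of $\mcC_M$ on their union. Since $Y_M$ is affine, it extends to a regular
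section $b_\bQ$. We have $\Res_L\omega_\bQ(y)=\kappa_{\bQ,y}$, and
$\Res_{L'}\omega_\bQ=0$ for $L'\not\subset L$. By \eqref{E:flags}, the
$W$-average of $\sum_\bQ b_\bQ\omega_\bQ$ is congruent to $\phi$ modulo
$\mcL^{k-1}$. Induction on $k$ finishes the proof.\qed

\subsection{Proof of Corollary~\ref{C:fractions}}
Sections in $\mcL_M$ have at most simple poles on a fixed divisor, and
$Y_M$ is finite over $\grs$. This gives finite generation. The part of
$\mcL_\grs$ indexed by the conjugates of $M_\grs$ is
$\mcL(T_\grs)^{W_\grs}$, which is torsion-free. For the other $M$ we have
$\dim Y_M<\dim T_\grs$, so the remaining part is torsion. Statement (1)
now follows from the formula for $\symb(e_\grs\delta)$.

For (2), an element $z\in Z_\grs$ lies in $\mcJ_G$ exactly when it kills
the torsion part and $z\mcL(T_\grs)^{W_\grs}\subset Z_\grs\mu_\grs$. The
group $N_W(M)/W^M$ acts generically freely on $Y_M$, so some invariant
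regular section of $\mcC_M$ is nonzero on every component. The first
condition thus means that $z$ vanishes on the stated $Y_M$.

Since $1\in\mcL(T_\grs)$, the second condition forces $z$ to vanish on the
zero divisor of $\mu_\grs$. Conversely, each component of this divisor
has multiplicity two and is fixed pointwise by a reflection in $W_\grs$
\cite[Section 5.4.2]{Sil2}. An invariant $z$ vanishing there vanishes to
order at least two. Any $\phi\in\mcL(T_\grs)$ has only simple poles, all
of which are poles of $\mu_\grs$. So $z\phi/\mu_\grs$ is regular.

These ideals are nonzero, and $\mcJ_G$ is their product. It therefore
contains a non-zero-divisor.\qed

\begin{remark}
The ideal $e_\grs\mcJ_G$ is radical. Consequently the endoscopic formula
of \cite[Conjecture 1.5]{BK} fails as stated for $G=\GL(2,D)$, with $D$ a
quaternion division algebra over a $p$-adic field. On the unramified
component, the Fargues--Scholze parameter of $(z_1,z_2)$ has eigenvalues
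$q^{\pm1/2}z_1,q^{\pm1/2}z_2$ \cite[Theorem 1.0.3]{HKW}. By
\cite[Theorem 6.3]{BK}, the conjectured ideal is generated by their
discriminant. This is divisible by the square of
$(1-z_1/z_2)(1-z_2/z_1)\in Z_\grs$, so that ideal is not radical.
\end{remark}

\section{The numerators for general linear groups}\label{S:GL}
\subsection{Necessity of the wheel conditions}
Let $G$ be a product of general linear groups. Representations induced
from unitary supercuspidal ones are irreducible \cite[Theorem 4.2]{BZ}.
By Section~\ref{SS:cuspidal}, $Y_M$ is then empty unless $M$ is conjugate
to $M_\grs$. Up to a constant, one has
$$
 \mu_\grs=\Delta_\grs/\Pi,\qquad
 \Pi=\prod_a\prod_{i\ne j}(1-q_a^{-1}z_{a,i}/z_{a,j});
$$
see \cite{AP}. By Theorem~\ref{T:main}, Theorem~\ref{T:GL} amounts to
\begin{equation}\label{E:GL}
 \mcL(T_\grs)^{W_\grs}=\Pi^{-1}\mcW_\grs .
\end{equation}
Condition \eqref{E:log} for divisors shows that an element of the left
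side is $f/\Pi$ with $f\in Z_\grs$. A locus \eqref{E:wheel} has
codimension two, and both $\Delta_\grs$ and $\Pi$ have order two along
it. So \eqref{E:log} forces $f$ to vanish there.

\subsection{Sufficiency}
Suppose first that there is one index $a$. Write $z_1,\dots,z_m$ for the
variables and put $r=q_a$. A \emph{string} of length $k$ is a sequence
$(u,ru,\dots,r^{k-1}u)$. For a partition $\mathbf k=(k_1\geq k_2\geq\cdots)$
of $m$, cut $\{1,\dots,m\}$ into consecutive blocks of these sizes. Put
$$
 p_{\mathbf k}=\prod_{i,\,i+1\text{ in one block}}(1-r^{-1}z_{i+1}/z_i),
 \qquad \Pi_{\mathbf k}=\Pi/p_{\mathbf k}.
$$
Let $U_{\mathbf k}$ be the locus where every block is a string.

The factors of $p_{\mathbf k}$ have normal crossings, and $\mu_\grs$ has a
pole of order $d$ along the intersection of any $d$ of them. Hence
$b/p_{\mathbf k}\in\mcL(T_\grs)$ for every Laurent polynomial $b$. With
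several indices $a$, the same holds for products of such fractions, and
$\mcW_\grs$ is the tensor product of the ideals for the separate indices.
So the following lemma completes the proof of \eqref{E:GL}.

\begin{lemma}
For one index $a$, the ideal $\mcW_\grs$ is spanned by the sums
$\sum_{w\in S_m}w(b\,\Pi_{\mathbf k})$.
\end{lemma}
\begin{proof}
These sums lie in $\mcW_\grs$ by the inclusion already proved. Let
$0\ne f\in\mcW_\grs$, and let $\mathbf k$ be the lexicographically largest
partition with $f|_{U_{\mathbf k}}\ne0$. We claim that $\Pi_{\mathbf k}$
divides $f$ on $U_{\mathbf k}$. The factors of $\Pi_{\mathbf k}$ inside
one block are nonzero constants there, so only factors linking different
blocks matter.

Specialize the blocks to strings one at a time. Suppose that this has
been done for the first $j-1$ blocks, and that we have divided by all
factors linking one of them to a variable outside it. These factors do
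not vanish identically under any specialization of the remaining
variables. So the quotient $f'$ is symmetric in the remaining variables
and vanishes on the loci \eqref{E:wheel} in them. By maximality of
$\mathbf k$, it also vanishes when $k_j+1$ of them form a string.

Put $k=k_j$, specialize block $j$ to $(u,\dots,r^{k-1}u)$, and let $v$ be
a later variable. We must show that $f'$ is divisible by
$$
 \prod_{c=0}^{k-1}(v-r^{c+1}u)(v-r^{c-1}u).
$$
The values $v=r^{-1}u$ and $v=r^ku$ lengthen the string, so they are
zeros. If $k\geq2$, the values $v=r^cu$ with $0\leq c\leq k-1$ are zeros
by \eqref{E:wheel}. It remains to see that they are double zeros for
$1\leq c\leq k-2$. Let $x_-,x,x_+$ be the variables specialized to
$r^{c-1}u,r^cu,r^{c+1}u$. Before this specialization, the restriction of
$f'$ to $v=x$ is divisible by $(x-rx_-)(x_+-rx)$. Its derivative in $x$
therefore vanishes at our point. By the symmetry in $x$ and $v$, this
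derivative is $2\,\partial f'/\partial v$. The factors for different $v$
are coprime, so the claim follows.

The function $w\Pi_{\mathbf k}$ is nonzero on $U_{\mathbf k'}$ only if every
factor of $p_{\mathbf k'}$ is a factor of $wp_{\mathbf k}$. This implies
that $\mathbf k'$ refines $\mathbf k$. For $\mathbf k'=\mathbf k$ it implies
that $w$ permutes the blocks of equal size, keeping the order inside
each. The regular function $f/\Pi_{\mathbf k}$ on $U_{\mathbf k}$ is
invariant under these permutations. Let $b$ be an extension of it to
$T_\grs$, divided by their number. Then $f-\sum_ww(b\,\Pi_{\mathbf k})$
vanishes on $U_{\mathbf k'}$ for all $\mathbf k'\geq\mathbf k$. Since
$U_{(1,\dots,1)}=T_\grs$, induction on $\mathbf k$ finishes the proof.
\end{proof}

\end{document}
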